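\documentclass{amsart}
\usepackage{amsmath, amssymb, url}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\numberwithin{equation}{section}

\def\A{\mathbb{A}}
\def\C{\mathbb{C}}
\def\N{\mathbb{N}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\O{\mathcal{O}}
\def\J{\mathcal{J}}
\def\U{\mathcal{U}}
\def\m{\mathfrak{m}}
\def\fa{\mathfrak{a}}
\def\p{\mathfrak{p}}
\def\q{\mathfrak{q}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ini}{in}

\begin{document}

\title{Eigenvaluations and Attraction Rates in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The orders of vanishing $c(f^n)$ of the iterates of a dominant germ $f:(\C^d,0)\to(\C^d,0)$ have an exponential growth rate $c_\infty$. For $d=2$, Favre and Jonsson \cite{FJ} showed that $c_\infty$ is a quadratic integer and that $c(f^n)$ is comparable to $c_\infty^n$. We treat every dimension, and more generally every local endomorphism $\sigma$ of a regular local ring of dimension $d$ for which $c_\infty$ is finite. We construct a semivaluation with $v(\sigma(a))=c_\infty\cdot v(a)$, and we prove that $c_\infty$ is an algebraic integer of degree at most $d$ and that $c(\sigma^n)$ is comparable to $c_\infty^n$. We also prove that the rate of a germ is determined by a finite jet.
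\end{abstract}

\maketitle

\section{Introduction}
Let $R$ be a regular local ring of dimension $d\ge1$, with maximal ideal $\m$ and residue field $k$. The \textit{order} of $a\in R$ is $\ord(a):=\sup\{n: a\in\m^n\}$. A \textit{local endomorphism} of $R$ is a ring endomorphism $\sigma$ with $\sigma(\m)\subseteq\m$, and its \textit{attraction rate} is
$$c(\sigma):=\min\{\ord(\sigma(a)) : a\in\m\}.$$
Since $c(\sigma^{n+m})\ge c(\sigma^n)c(\sigma^m)$, the \textit{asymptotic attraction rate}
$$c_\infty=c_\infty(\sigma):=\lim_{n\to\infty}c(\sigma^n)^{1/n}=\sup_{n\ge1}c(\sigma^n)^{1/n}$$
exists in $[1,\infty]$. The main example is $\sigma(P)=P\circ f$ for a holomorphic germ $f:(\C^d,0)\to(\C^d,0)$. Then $c_\infty$ measures how strongly the origin attracts nearby points. It is finite if $f$ is \textit{dominant}, that is, if its Jacobian determinant is not identically zero (Remark \ref{finite}).

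A \textit{semivaluation} on $R$ will mean a map $v:R\to[0,\infty]$ which is positive on $\m$ and satisfies
$$v(0)=\infty,\quad v(1)=0,\quad v(ab)=v(a)+v(b),\quad v(a+b)\ge\min\{v(a),v(b)\}.$$
For an ideal $\fa$ we write $v(\fa)$ for the least value of $v$ on $\fa$. We call $v$ \textit{proper} if $v(\m)<\infty$. A proper $v$ is an \textit{eigenvaluation} of $\sigma$, with \textit{eigenvalue} $\rho$, if
$$v(\sigma(a))=\rho\cdot v(a)\qquad\mbox{for all } a\in R.$$

In dimension one, $c(\sigma^n)=c(\sigma)^n$. In dimension two, Favre and Jonsson \cite[Theorem A]{FJ} proved for dominant holomorphic germs that $c_\infty$ is a quadratic integer and that $\delta c_\infty^n\le c(\sigma^n)\le c_\infty^n$ for some $\delta>0$. Gignac and Ruggiero found linear recursions for the sequence $c(\sigma^n)$ \cite{GR1} and treated normal surface singularities \cite{GR2}. The recent preprint \cite{X} carries the theorem of Favre and Jonsson over to two-dimensional regular local rings. These proofs rest on the fact that the normalized semivaluations form a tree, or a graph with trees attached.

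For $d\ge3$ there is no such structure. As far as we know, it has been open whether $c_\infty$ is even an algebraic number. The need for eigenvaluations in higher dimension is raised in \cite[\S6]{LM}, and Yoshikawa \cite{Y} constructs divisorial ones for certain germs that come from int-amplified endomorphisms. In the related problem of degree growth, Dang and Favre \cite{DF} and Abboud and Xie \cite{AX} obtain eigenvaluations at infinity under a spectral gap hypothesis, while the growth rate for a rational map can be transcendental \cite{BDJ}.

We prove the following for every $d$, every $R$ and every $\sigma$ with $c_\infty<\infty$ (Theorems \ref{main} and \ref{jet}).
\begin{itemize}
\item There is an eigenvaluation with eigenvalue $c_\infty$.
\item The number $c_\infty$ is an algebraic integer of degree at most $d$, and none of its conjugates has larger modulus.
\item There is $\delta>0$ such that $\delta c_\infty^n\le c(\sigma^n)\le c_\infty^n$ for all $n$.
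\item If $\sigma$ is a $k$-algebra endomorphism of $k[[x_1,\ldots,x_d]]$, then $c_\infty$ does not change when $\sigma$ is modified in sufficiently high order.
\end{itemize}
We do not address the normal forms or the invariant plurisubharmonic functions that \cite{FJ} also provides in dimension two.

Our starting point is Pal's work on multiplicative valued difference fields \cite{P}, whose defining axiom is the identity $v(\sigma(a))=\rho\cdot v(a)$. Under it, the monomial $a^{i_0}\sigma(a)^{i_1}\cdots\sigma^n(a)^{i_n}$ has value $|I|_\rho\cdot v(a)$, where
$$|I|_\rho:=i_0+i_1\rho+\cdots+i_n\rho^n$$
is the \textit{$\rho$-length} of $I=(i_0,\ldots,i_n)$. The Basic Calculation in \cite[\S4]{P} makes two observations. Cancellation between such monomials forces $\rho$ to be algebraic. And after a generic perturbation, the value of a Taylor expansion is the least value of its terms.

We apply the second observation to $\sigma$ itself, perturbing it generically in order $N$. The perturbed dynamics is governed by minima of linear forms, so an eigenvaluation, with some eigenvalue $\rho_N$, can be found by averaging (Section 4). The first observation bounds the degree of $\rho_N$ by $d$. The perturbation also allows a uniform approximation of the eigenvaluation, by the method of Ein, Lazarsfeld and Smith \cite{ELS} (Section 5). From this we deduce that $\rho_N$ is an algebraic integer that dominates its conjugates (Section 7). The $\rho_N$ therefore lie in a finite set. Since they tend to $c_\infty$, they are eventually equal to it (Section 8).

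No assumption on the characteristic is needed. In mixed characteristic $\sigma$ fixes a prime $p\in\m$, and this forces $c_\infty=1$, just as it forces $\rho=1$ in \cite{P}. So the work lies in equal characteristic.

\bigskip
\section{Weak Perron Numbers}
\begin{defn}
A \textit{weak Perron number} is a real algebraic integer $\rho\ge1$ all of whose complex conjugates have modulus at most $\rho$.
\end{defn}

\begin{rmk}\label{northcott}
Given $d$ and $B$, only finitely many weak Perron numbers $\rho\le B$ have degree at most $d$. Indeed, the coefficients of their minimal polynomials are bounded integers.
\end{rmk}

\begin{lem}\label{perron}
Let $\rho\ge1$, $C>0$ and $\alpha_1,\ldots,\alpha_e$ be real numbers. Suppose that each power $\rho^n$, $n\ge0$, can be written as $\sum_i l_i\alpha_i$ with $l_i\in\Z$ and $|l_i|\le C\rho^n$. Then $\rho$ is a weak Perron number.
\end{lem}
\begin{proof}
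The ring $\Z[\rho]$ lies in the finitely generated group $\sum_i\Z\alpha_i$, so $\rho$ is an algebraic integer. Extend a given field embedding $\Q(\rho)\to\C$ to a $\Q$-linear map $\chi:\R\to\C$. Then
$$|\chi(\rho)|^n=|\chi(\rho^n)|\le C\rho^n\sum_i|\chi(\alpha_i)|$$
for all $n$, and hence $|\chi(\rho)|\le\rho$.
\end{proof}

\bigskip
\section{Preliminaries}
In Sections 3--7, $k$ is any field, $R=k[[x]]$ with $x=(x_1,\ldots,x_d)$, and $\sigma$ is any local endomorphism of $R$. We do not assume that $\sigma(k)\subseteq k$.

Semivaluations are compared pointwise, and their limits are taken pointwise in $[0,\infty]$. Every semivaluation vanishes on units and satisfies $v(\m)=\min_iv(x_i)$, and a proper one satisfies $v\ge v(\m)\ord$. A limit of semivaluations that is positive on $\m$ is a semivaluation. We write $v\sigma$ for the semivaluation $v\circ\sigma$, which need not be proper.

A map $k[x]\to[0,\infty]$ that satisfies the semivaluation axioms and is positive on the $x_i$ extends uniquely to a semivaluation on $R$: the value of a series is the limit of the values of its truncations. So we may construct and compare semivaluations on $k[x]$.

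For $P\in R$ and $I\in\N^d$, the Taylor coefficient $P_{(I)}\in R$ is defined by
$$P(x+y)=\sum_I P_{(I)}(x)\,y^I.$$
We put $|I|:=i_1+\cdots+i_d$. Note that $(P_{(I)})_{(J)}$ is an integer multiple of $P_{(I+J)}$.

Let $v$ be a proper semivaluation. Its graded ring
$$\gr_vR:=\bigoplus_{\gamma\in[0,\infty)}\{v\ge\gamma\}/\{v>\gamma\}$$
is a domain whose part of degree $0$ is $k$. Each $P$ with $v(P)<\infty$ has a non-zero \textit{initial form} $\ini_vP$ of degree $v(P)$.

\begin{defn}
A tuple $z=(z_1,\ldots,z_e)$ of elements of $\m$ of finite value is \textit{$v$-generic} if the $\ini_vz_i$ are algebraically independent over $k$. Equivalently, for each non-zero polynomial $F$ over $k$, the value $v(F(z))$ is the least value of a monomial $z^I$ occurring in $F$. A maximal $v$-generic tuple is a \textit{$v$-basis}.
\end{defn}

If $z$ is $v$-generic, then a semivaluation $u$ agrees with $v$ on $k[z]$ exactly when $u(z_i)=v(z_i)$ for all $i$ and $z$ is $u$-generic. The next lemma is a form of Abhyankar's inequality.

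\begin{lem}\label{abh}
A $v$-generic tuple has length $e\le d$.
\end{lem}
\begin{proof}
The monomials $z^I$ of value less than $n\,v(\m)$ are linearly independent modulo $\m^n$. Their number grows like $n^e$, whereas $\dim_kR/\m^n$ grows like $n^d$.
\end{proof}

Hence every element of $\m$ of finite value belongs to a $v$-basis, and the initial forms of a $v$-basis are a transcendence basis of $\gr_vR$ over $k$. Once $v$ is fixed on a basis, any finite part of $\gr_vR$ is determined by finitely many strict lower bounds:

\begin{lem}\label{stable}
Let $z$ be a $v$-basis, and let $y_1,\ldots,y_l\in R$ have finite value. There are finitely many pairs $(G_i,\gamma_i)\in R\times\R$ with $v(G_i)>\gamma_i$ and with the following property. If a semivaluation $u$ agrees with $v$ on $k[z]$ and $u(G_i)>\gamma_i$ for all $i$, then
\begin{enumerate}
\item $u(y_j)=v(y_j)$ for all $j$;
\item $\ini_vy_j\mapsto\ini_uy_j$ defines an isomorphism of $k$-algebras
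$$k[\ini_vy_1,\ldots,\ini_vy_l]\to k[\ini_uy_1,\ldots,\ini_uy_l].$$
\end{enumerate}
\end{lem}
\begin{proof}
Grade the polynomial ring $k[Z,Y]$ by giving $Z_i$ weight $v(z_i)$ and $Y_j$ weight $v(y_j)$. Let $\p$ be the kernel of the map to $\gr_vR$ that sends the variables to the corresponding initial forms. It is a homogeneous prime ideal. A homogeneous $F$ of weight $\gamma$ lies in $\p$ if and only if $v(F(z,y))>\gamma$.

Since $\ini_vy_j$ is non-zero and algebraic over $k[\ini_vz]$, the ideal $\p$ contains a homogeneous element
$$F_j=\sum_n A_{j,n}(Z)Y_j^n\qquad\mbox{with }A_{j,0}\ne0.$$
Complete $F_1,\ldots,F_l$ to a finite system $(F_i)$ of homogeneous generators of $\p$. Let $\gamma_i$ be the weight of $F_i$, and put $G_i:=F_i(z,y)$.

Let $u$ be as in the statement, and suppose that $u(y_j)\ne v(y_j)$. The term $A_{j,0}(z)$ of $G_j$ has $u$-value $\gamma_j$. A term $A_{j,n}(z)y_j^n$ with $n\ge1$ and $A_{j,n}\neq0$ has $u$-value $\gamma_j+n(u(y_j)-v(y_j))$. So the least of these values is attained only once, and $u(G_j)\le\gamma_j$. This contradiction proves (1).

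By (1), the $u$-initial forms also define a graded map $k[Z,Y]\to\gr_uR$. Its kernel $\q$ contains every $F_i$, so $\q\supseteq\p$. Moreover $\q\cap k[Z]=0$, because $z$ is $u$-generic. The domain $k[Z,Y]/\p$ is algebraic over $k[Z]$, so each of its non-zero ideals contains a non-zero element of $k[Z]$. Thus $\q=\p$, which gives (2).
\end{proof}

\bigskip
\section{Thickening and Perturbed Eigenvaluations}
For a semivaluation $v$ and a real number $s>0$, put
\begin{equation}\label{H}
H_sv(P):=\min_I\big\{v(P_{(I)})+|I|s\big\}.
\end{equation}
This is the value of $P(x+y)$ for generic $y_1,\ldots,y_d$ of value $s$, as in \cite[\S4]{P}. The same formula underlies Berkovich's contractions of analytic spaces \cite[Chapter 6]{B}.

\begin{lem}\label{thick}
$H_sv$ is a proper semivaluation, and the following hold.
\begin{enumerate}
\item $\min\{v,s\}\le H_sv\le v$ and $H_sv\le s\ord$. For $P\ne0$, only indices with $|I|\le\ord P$ can attain the minimum in \eqref{H}.
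\item $H_sv$ is non-decreasing and continuous in $(s,v)$, and $H_{ts}(tv)=tH_sv$ for $t>0$.
\item $H_sv(P_{(I)})\ge H_sv(P)-|I|s$ for all $P$ and $I$.
\end{enumerate}
\end{lem}
\begin{proof}
The map $P\mapsto P(x+y)$ is a ring homomorphism, so $H_sv$ is a semivaluation by Gauss's lemma. The first two inequalities of (1) come from separating $I=0$ from the other indices. If $P\neq0$, then $P_{(I)}$ is a unit for some $I$ with $|I|=\ord P$. This gives the rest of (1), and properness. So \eqref{H} is a minimum over a finite set that does not depend on $s$ or $v$, and (2) follows. Finally, $v((P_{(I)})_{(J)})\ge v(P_{(I+J)})$ gives (3).
\end{proof}

\begin{defn}
A semivaluation is \textit{thick} if it has the form $H_sw$. For an integer $N\ge1$ and a proper $v$, we put
$$\Phi_Nv:=H_{Nv(\m)}(v\sigma).$$
\end{defn}

A thick semivaluation is finite on non-zero elements, so it is a valuation. When $\sigma$ comes from a germ $f$, one may think of $\Phi_N$ as the action of $f$ plus generic terms of order $N$. By Lemma \ref{thick}, $\Phi_Nv$ is non-decreasing in $v$ and in $N$, is continuous and homogeneous in $v$, and satisfies
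\begin{equation}\label{bounds}
v(\m)\ord\le\Phi_Nv\le Nv(\m)\ord,\qquad \min\{v\sigma,Nv(\m)\}\le\Phi_Nv\le v\sigma.
\end{equation}
If $v(x_i)=v(\m)$, then
\begin{equation}\label{values}
\Phi_Nv(P)=\min_I v\big(\sigma(P_{(I)})\,x_i^{N|I|}\big),\qquad\mbox{and so}\qquad (\Phi_Nv)(R)\subseteq v(R).
\end{equation}
This inclusion is the reason for taking $N$ to be an integer.

\begin{thm}\label{fixed}
For each $N\ge1$ there are a real number $\rho_N\ge1$ and a thick valuation $v_N$ such that
$$\Phi_Nv_N=\rho_Nv_N,\qquad v_N(\m)=1,\qquad \ord\le v_N\le N\ord.$$
\end{thm}
\begin{proof}
Write $\Phi$ for $\Phi_N$.

\medskip
\textit{Step 1: The growth rate.} Put $a_n:=(\Phi^n\ord)(\m)$. By \eqref{bounds}, the sequence $(a_n)$ is non-decreasing and
$$a_n\ord\le\Phi^n\ord\le Na_n\ord.$$
Applying $\Phi^m$ gives $a_na_m\le a_{n+m}\le Na_na_m$. So $(a_n)$ is supermultiplicative and $(Na_n)$ is submultiplicative. By Fekete's lemma there is $\rho\ge1$ with
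\begin{equation}\label{fekete}
\rho^n/N\le a_n\le\rho^n\qquad\mbox{for all }n.
\end{equation}

\medskip
\textit{Step 2: Averaging.} To a sequence $s=(s_0,s_1,\ldots)$ of positive reals we attach the valuations
$$w^s_0:=s_0\ord,\qquad w^s_{n+1}:=H_{s_{n+1}}(w^s_n\sigma).$$
By Lemma \ref{thick}(1) and induction on $n$, for $P\ne0$ the number $w^s_n(P)$ is the minimum of finitely many linear forms in $s_0,\ldots,s_n$. These forms have coefficients in $\N$ and depend only on $n$ and $P$. The same is then true of $w^s_n(\m)$. Call $s$ \textit{admissible} if
$$s_{n+1}\le N\,w^s_n(\m)\qquad\mbox{for all }n\ge0.$$
This is a system of homogeneous linear inequalities, each in finitely many variables. So admissibility is preserved by positive linear combinations, and by termwise limits with positive terms.

It is also preserved by the shift $s':=(s_1,s_2,\ldots)$. Indeed $w^s_1\le s_1\ord=w^{s'}_0$, so $w^s_{n+1}\le w^{s'}_n$ for all $n$, and
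$$s'_{n+1}=s_{n+2}\le Nw^s_{n+1}(\m)\le Nw^{s'}_n(\m).$$

The sequence $s=(1,Na_0,Na_1,\ldots)$ has $w^s_n=\Phi^n\ord$, so it is admissible. Hence $(a_{j+n})_{n\ge0}$ is admissible for each $j\geq 0$. Put $b_j:=a_j\rho^{-j}$, which lies in $[1/N,1]$. For each $M\geq 1$ we obtain the admissible sequence with $n$-th term
$$\frac1M\sum_{j=0}^{M-1}\rho^{-j}a_{j+n}=\rho^n\cdot\frac1M\sum_{j=0}^{M-1}b_{j+n}.$$
Let $M\to\infty$ along a subsequence on which $\frac1M\sum_{j<M}b_j$ converges, say to $b>0$. Since $(b_j)$ is bounded, $\frac1M\sum_{j<M}b_{j+n}$ tends to the same $b$ for each $n$. We conclude that the geometric sequence $(1,\rho,\rho^2,\ldots)$ is admissible.

\medskip
\textit{Step 3: Two monotone limits.} Take $s=(1,\rho,\rho^2,\ldots)$, so that the finite values of $w_n^s$ are $\rho$-lengths, and put $u_n:=\rho^{-n}w^s_n$. Then
$$u_0=\ord,\qquad u_{n+1}=\rho^{-1}H_\rho(u_n\sigma),\qquad u_n(\m)\ge\rho/N,$$
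where the last inequality is admissibility. We have $u_1\le u_0$ by Lemma \ref{thick}(1). So $(u_n)$ decreases to a semivaluation $u\le\ord$ with $Nu(\m)\ge\rho$, and
$$\rho u=H_\rho(u\sigma)\le\Phi u.$$
It follows that the sequence $\rho^{-n}\Phi^nu$ is non-decreasing. By Step 1 it is bounded:
$$\rho^{-n}\Phi^nu\le\rho^{-n}\Phi^n\ord\le N\ord.$$
Its limit $v$ is proper and satisfies $\Phi v=\rho v$. Put $\rho_N:=\rho$ and $v_N:=v/v(\m)$. Then $v_N=H_{N/\rho}(\rho^{-1}v_N\sigma)$, so $v_N$ is thick and $v_N\le N\ord$.
\end{proof}

\begin{lem}\label{limit}
For all $N$ and $n$ we have $c(\sigma^n)\ge\rho_N^n/N$, and so $\rho_N\le c_\infty$. If $c_\infty<\infty$, then $\rho_N\to c_\infty$ as $N\to\infty$.
\end{lem}
\begin{proof}
By \eqref{bounds},
\begin{equation}\label{almost}
\min\{v_N\sigma,N\}\le\rho_Nv_N\le v_N\sigma.
\end{equation}
For $P\in\m$ the second inequality gives $N\ord(\sigma^nP)\ge v_N(\sigma^nP)\ge\rho_N^n$. This is the first claim.

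Now fix $n\geq 1$ and let $N>c_\infty^n$, so that $\rho_N^n<N$. Choose $i$ with $v_N(x_i)=1$. By \eqref{almost} and induction, $v_N(\sigma^jx_i)=\rho_N^j$ for $j\le n$. Hence $c(\sigma^n)\le\ord(\sigma^nx_i)\le\rho_N^n$. So $c(\sigma^n)^{1/n}\le\rho_N\le c_\infty$ for all large $N$. Since $n$ was arbitrary, the second claim follows.
\end{proof}

\bigskip
\section{Approximating Thick Valuations}
Our construction does not show that the value group of $v_N$ is finitely generated. In this section we approximate a thick valuation by valuations whose value groups are. We use two known results.

The first is subadditivity of multiplier ideals \cite{DEL}, \cite[Theorem 9.5.20]{La}. Let $X$ be a smooth variety over an algebraically closed field of characteristic zero. For an effective $\Q$-divisor $D$ with log resolution $\pi:Y\to X$, put $\J(D):=\pi_*\O_Y(K_{Y/X}-\lfloor\pi^*D\rfloor)$. Then
$$\J(D_1+D_2)\subseteq\J(D_1)\,\J(D_2).$$
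We also recall that $\J(D)=\O_X(-D)$ when $D$ is integral.

The second is \cite[Tag 00QK]{St}. Let $\O_0$ be a valuation ring with fraction field $K_0$ and residue field $k_0$, and let $B\supseteq\O_0$ be a domain of finite type over $\O_0$. If $B\otimes k_0\ne0$, then
\begin{equation}\label{fibre}
\dim(B\otimes k_0)=\dim(B\otimes K_0).
\end{equation}

The following lemma adapts to thick valuations the arguments given for Abhyankar valuations in \cite{ELS} and, in positive characteristic, in \cite{D}.

\begin{lem}\label{uniform}
Suppose $k$ is algebraically closed and $v=H_sw$. Put $\fa_\gamma:=\{P\in k[x]:v(P)\ge\gamma\}$. If $m>0$ and $u$ is a semivaluation with $u(\fa_m)\ge m$, then
$$u\ge\frac{m}{m+ds}\,v.$$
\end{lem}
\begin{proof}
It suffices to show that
\begin{equation}\label{contain}
\fa_{\ell(m+ds)}\subseteq\fa_m^{\ell}\qquad\mbox{for infinitely many integers }\ell\ge1.
\end{equation}
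Indeed, let $P$ be a non-zero polynomial with $v(P)>0$, and put $n:=\lceil\ell(m+ds)/v(P)\rceil$. Then $P^n\in\fa_m^\ell$, so $u(P)\ge\ell m/n$, and we let $\ell\to\infty$.

To prove \eqref{contain}, take a non-zero $P\in\fa_{\ell(m+ds)}$.

\medskip\noindent
\textbf{Case I. $k$ has characteristic zero.}

Here $\ell$ is arbitrary. Let $D$ be the divisor of $P$ on $\A^d$. By subadditivity, $P\in\J(D/\ell)^\ell$. So it is enough to show that $v(Q)\ge m$ for all $Q\in\J(D/\ell)$.

Extend $v$ to $k(x)$ and write $\partial_i=\partial/\partial x_i$. By Lemma \ref{thick}(3), $v(\partial_it/t)\ge-s$ for all non-zero polynomials $t$, and hence for all $t\in k(x)^\times$. Let $\pi:Y\to\A^d$ be a log resolution of $D$. Since $\pi$ is proper, $v$ has a center on $Y$. So $v\ge0$ on $\O_{Y,y}$ for some closed point $y$. Choose local coordinates $t_1,\ldots,t_d$ at $y$ such that $\pi^*D$ is locally supported in $\{t_1\cdots t_d=0\}$, and put
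$$h:=t_1\cdots t_d\,\det(\partial x_i/\partial t_j).$$
Then $h^{-1}=\det(\partial_it_j/t_j)$, so $v(h)\le ds$.

The determinant in the definition of $h$ is a local equation of $K_{Y/\A^d}$. Hence, for non-zero $Q\in\J(D/\ell)$, the divisor of $Qh$ is at least $\pi^*D/\ell$ near $y$. This means that $(Qh)^\ell/P\in\O_{Y,y}$. Therefore $v(Q)\ge v(P)/\ell-ds\ge m$.

\medskip\noindent
\textbf{Case II. $k$ has characteristic $p>0$.}

Let $\ell$ be a power of $p$ and put $L:=(\ell-1,\ldots,\ell-1)$. Write $P=\sum_{I\le L}Q_I^\ell\,x^I$ with $Q_I\in k[x]$. By Lucas's theorem, $\binom{n}{\ell-1}$ equals $1$ in $k$ if $n\equiv-1\pmod\ell$, and equals $0$ otherwise. Thus
$$Q_I^\ell=(x^{L-I}P)_{(L)}.$$
Lemma \ref{thick}(3) gives $\ell\,v(Q_I)\ge v(P)-d\ell s\ge\ell m$. So every $Q_I$ lies in $\fa_m$, and $P\in\fa_m^\ell$.
\end{proof}

\begin{prop}\label{approx}
Let $v$ be thick, with $v(x_1)=v(\m)=1$. Let $z=(z_1,\ldots,z_e)$ be a $v$-generic tuple of polynomials with $z_1=x_1$, and let $0<\eta<1$. Then there are a semivaluation $u$ and real numbers $\alpha_1,\ldots,\alpha_e,C$ such that
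\begin{enumerate}
\item $u=v$ on $k[z]$, and $u\ge(1-\eta)v$ on $R$;
\item every finite $\gamma\in u(R)$ has the form $\sum_il_i\alpha_i$ with $l_i\in\Z$ and $|l_i|\le C\gamma$.
\end{enumerate}
\end{prop}
\begin{proof}
Write $v=H_sw$. We may assume that $k$ is algebraically closed. Indeed, $w$ extends from $k[x]$ to a semivaluation $\bar w$ on the integral extension $\bar k[x]$, and then $H_s\bar w$ extends $v$. The initial forms of the $z_i$ stay algebraically independent over $\bar k$, since $\bar k$ is algebraic over $k$. A solution $u$ over $\bar k$ restricts to a solution over $k$.

\medskip
\textit{Step 1: Construction of $u$.} Choose an integer $m\geq1$ with $m/(m+ds)\ge1-\eta$, and generators $Q_1,\ldots,Q_M$ of $\fa_m$. Put $K:=k(x)$ and $K_0:=k(z)$. Let $\O_0$ be the valuation ring of $v|_{K_0}$, with residue field $k_0$, and put
$$B:=\O_0[x_1,\ldots,x_d,\;Q_1/x_1^m,\ldots,Q_M/x_1^m].$$
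This ring lies in the valuation ring of $v$, so $B\otimes k_0\ne0$. Its fraction field is $K$, so $\dim(B\otimes k_0)=d-e$ by \eqref{fibre}. Hence there are a prime $\p$ of $B$ over the maximal ideal of $\O_0$, and elements $g_1,\ldots,g_{d-e}\in B$ whose images in $B/\p$ are algebraically independent over $k_0$.

Take a valuation ring of $K$ dominating $B_\p$. It dominates $\O_0$, so its valuation $u$ extends $v|_{K_0}$. By the choice of the $g_j$,
$$u\Big(\sum_Ja_Jg^J\Big)=\min_Jv(a_J)\qquad\mbox{for }a_J\in K_0.$$
So $y:=(z,g)$ is a transcendence basis of $K$ over $k$. Since $z$ is $v$-generic, every non-zero polynomial $F$ over $k$ satisfies
\begin{equation}\label{mono}
u(F(y))=\sum_{i=1}^en_iv(z_i)\qquad\mbox{for some integers }0\le n_i\le\deg F.
\end{equation}
As $K$ is finite over $k(y)$, we may regard $u$ as real-valued. It is non-negative on $B$, so it is non-negative on $k[x]$ and $u(\fa_m)\ge m$. Since $x_i^m\in\fa_m$, we get $u(x_i)\ge1$ for all $i$. Thus $u$ defines a semivaluation on $R$, and (1) follows from Lemma \ref{uniform}.

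\medskip
\textit{Step 2: The values of $u$.} Put $r:=[K:k(y)]$ and fix a basis of $K$ over $k(y)$. Multiplication by $x_i$ has a matrix of the form $M_i/h$, where $h$ and the entries of the $M_i$ are polynomials in $y$, all of degree at most some $b$.

Let $\gamma=u(P)$ be finite, with $P\in R$. Discarding the terms of $P$ of degree greater than $\gamma$ does not change $u(P)$. So we may assume that $P$ is a polynomial of degree $n\le\gamma$. Multiplication by $h^nP$ has a matrix $M_P$ with entries in $k[y]$ of degree at most $bn$. Hence $P$ is a root of the non-zero polynomial
$$\det(h^nT-M_P)=\sum_{j=0}^rF_j(y)T^j,\qquad \deg F_j\le rbn.$$
Two non-zero terms of the sum $\sum_jF_j(y)P^j=0$ must have the same value. So
$$(j-j')\,\gamma=u(F_{j'}(y))-u(F_j(y))\qquad\mbox{for some }0\le j'<j\le r.$$
By \eqref{mono}, statement (2) holds with $\alpha_i:=v(z_i)/r!$ and $C:=r!\,rb$.
\end{proof}

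\bigskip
\section{Examples and Counter-examples}
Before proving the main results we show what limits them. In this section $k=\C$ and $\sigma$ is a $\C$-algebra endomorphism.

\begin{example}\label{monomial}
Let $A=(a_{ij})$ be an irreducible $d\times d$ matrix over $\N$ with spectral radius $\rho\geq1$, and put $\sigma(x_i):=\prod_jx_j^{a_{ij}}$. The orders of the $\sigma^n(x_i)$ are the entries of $A^n(1,\ldots,1)^T$. Since $A$ has a positive eigenvector for $\rho$, we get $c_\infty=\rho$. By Lind's theorem \cite{Li} (see also \cite{BS}), every weak Perron number is the spectral radius of such a matrix, for some $d$.

The germ $(x_2,\ldots,x_d,x_1^2)$ has $c_\infty=2^{1/d}$. So degree $d$ occurs in dimension $d$.
\end{example}

\begin{example}
The germ $(x_1^2,x_2^3)$ has $c_\infty=2$. An eigenvaluation with eigenvalue $2$ satisfies $3v(x_2)=2v(x_2)$, so $v(x_2)=\infty$. This is why we allow infinite values.
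\end{example}

\begin{example}\label{nonint}
The eigenvalue of an eigenvaluation need not be an algebraic integer. Take the germ $(x_2,\;x_2^2-x_1^5)$. Here $c(\sigma^n)=2^{n-1}$ for $n\ge1$, so $c_\infty=2$.

Equip the Hahn field $\C((t^\Q))$, with valuation $v_t$, with the automorphism $\phi$ given by $t^\gamma\mapsto t^{5\gamma/2}$. This is one of the multiplicative valued difference fields of \cite[\S7]{P}. The map
$$\epsilon\mapsto\Big((1+\phi(\epsilon))^2-t^{5/4}(1+\phi^2(\epsilon))\Big)^{1/5}-1$$
preserves the maximal ideal and multiplies the valuations of differences by at least $5/2$. So it has a fixed point $\epsilon$, and $a:=t(1+\epsilon)$ satisfies $\phi^2(a)=\phi(a)^2-a^5$. Hence $v(P):=v_t(P(a,\phi(a)))$ is an eigenvaluation with eigenvalue $5/2$.
\end{example}

\begin{example}
In dimension three, $c(\sigma^n)$ need not eventually satisfy a linear recursion, so integrality cannot be proved by finding one. The mechanism is the one found by Hasselblatt and Propp \cite{HP} for degrees of monomial maps.

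Take the germ $(x_2^2,\;x_3,\;x_1^2x_3)$. Its exponent matrix is primitive, with characteristic polynomial $(T-2)(T^2+T+2)$ and eigenvector $(1,1,2)^T$ for the eigenvalue $2$. Let $a_n$ and $b_n$ be the orders of $\sigma^n(x_1)$ and $\sigma^n(x_2)$. Then $c(\sigma^n)=\min\{a_n,b_n\}$ for large $n$, and
$$a_n-b_n=\frac{\zeta^n-\bar\zeta^n}{\zeta-\bar\zeta},\qquad \zeta=\frac{-1+\sqrt{-7}}{2}.$$
The only roots of unity in $\Q(\sqrt{-7})$ are $\pm1$, so $\zeta/\bar\zeta$ is not a root of unity. Hence $a_n-b_n$ takes both signs infinitely often along every arithmetic progression. The zero set of $c(\sigma^n)-a_n$ is therefore infinite and contains no infinite arithmetic progression. By the Skolem--Mahler--Lech theorem, no tail of this sequence is linearly recurrent. Since $(a_n)$ is linearly recurrent, no tail of $(c(\sigma^n))$ is.
\end{example}

\bigskip
\section{Integrality Theorem}
We return to an arbitrary field $k$ and an arbitrary local endomorphism of $k[[x]]$. We show that the behaviour of Example \ref{nonint} does not occur for the perturbed operators. Value groups are used in a similar way to bound the degree of an eigenvalue in \cite[Lemma 8.7]{J} and \cite[\S6]{DF}.

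\begin{thm}[Integrality Theorem]\label{integral}
For every $N\geq1$, the number $\rho_N$ is a weak Perron number of degree at most $d$.
\end{thm}
\begin{proof}
Write $\Phi,v,\rho$ for $\Phi_N,v_N,\rho_N$. Renumber the variables so that $v(x_1)=1$.

\medskip
\textit{Step 1: The degree.} By \eqref{values}, $\rho\cdot v(R)\subseteq v(R)$. So there are $P_0,\ldots,P_d\in\m$ with $v(P_j)=\rho^j$. The monomial $P_0^{i_0}\cdots P_d^{i_d}$ has value $|I|_\rho$. If the $\rho$-lengths of all $I\in\N^{d+1}$ were distinct, then $(P_0,\ldots,P_d)$ would be $v$-generic, contrary to Lemma \ref{abh}. So $|I|_\rho=|J|_\rho$ for some $I\ne J$, and $\rho$ is algebraic of degree at most $d$.

\medskip
\textit{Step 2: Initial forms for $\Phi u$.} Let $\xi=(\xi_1,\ldots,\xi_d)$ be new variables. Let $S$ be the ring of series $\sum_Ia_I\xi^I$ over $R$ whose coefficients tend to $0$ in the $\m$-adic topology. We have a ring homomorphism
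$$\tau:R\to S,\qquad\tau(P):=\sum_I\tau_I(P)\,\xi^I,\qquad\tau_I(P):=\sigma(P_{(I)})\,x_1^{N|I|}.$$
Let $u$ be a semivaluation with $u(\m)=u(x_1)=1$. Extend it to $S$ by $\tilde u(\sum_I a_I\xi^I):=\min_Iu(a_I)$. The graded ring of $\tilde u$ is $(\gr_uR)[\xi]$, and $\Phi u=\tilde u\circ\tau$ by \eqref{values}. So $\tau$ induces an injective ring homomorphism
$$\gr_{\Phi u}R\to(\gr_uR)[\xi],\qquad \ini_{\Phi u}P\mapsto T_u(P):=\sum_I\ini_u(\tau_I(P))\,\xi^I,$$
where the sum runs over those $I$ for which $u(\tau_I(P))$ is least. On $k$ this map is the endomorphism $\bar\sigma$ induced by $\sigma$ on the residue field. Hence a tuple $z$ of non-zero elements of $\m$ is $\Phi u$-generic if and only if the $T_u(z_i)$ are algebraically independent over $\bar\sigma(k)$.

\medskip
\textit{Step 3: An invariant set.} Choose a $v$-basis $z$ with $z_1=x_1$. After truncation we may assume that the $z_i$ are polynomials. Let $y$ list $x_1,\ldots,x_d$ and all the non-zero $\tau_I(z_i)$ with $|I|\le\ord z_i$. These elements have finite value, because $v$ is thick. Let $(G_j,\gamma_j)$ be the pairs given by Lemma \ref{stable}, and choose $0<\eta<1$ with $(1-\eta)v(G_j)>\gamma_j$ for all $j$. Let $\U$ be the set of semivaluations $u$ such that
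$$u=v\mbox{ on }k[z]\qquad\mbox{and}\qquad u\ge(1-\eta)v.$$
We claim that $\rho^{-1}\Phi$ maps $\U$ into itself.

Let $u\in\U$. Monotonicity and homogeneity give $\rho^{-1}\Phi u\ge(1-\eta)v$. By Lemma \ref{stable}(1), $u$ and $v$ agree on the entries of $y$. So $u(\m)=u(x_1)=1$. In view of Lemma \ref{thick}(1), we also get $\Phi u(z_i)=\Phi v(z_i)=\rho v(z_i)$, with the minimum attained at the same indices $I$. The isomorphism of Lemma \ref{stable}(2), extended to polynomials in $\xi$, therefore sends $T_v(z_i)$ to $T_u(z_i)$. Since $\Phi v=\rho v$, the tuple $z$ is $\Phi v$-generic. By Step 2 it is $\Phi u$-generic as well. Thus $\rho^{-1}\Phi u=v$ on $k[z]$, and the claim holds.

\medskip
\textit{Step 4: Conclusion.} Let $u\in\U$ be given by Proposition \ref{approx}. By Step 3, $\rho^{-n}\Phi^nu\in\U$ for all $n$. Evaluating at $x_1$ and using \eqref{values} repeatedly, we find that
$$\rho^n=(\Phi^nu)(x_1)\in u(R)\qquad\mbox{for all }n\ge0.$$
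By Proposition \ref{approx}(2) and Lemma \ref{perron}, $\rho$ is a weak Perron number.
\end{proof}

\bigskip
\section{Attraction Rates in Regular Local Rings}
We can now remove the perturbation.

\begin{thm}\label{main}
Let $R$ be a regular local ring of dimension $d\ge1$, and let $\sigma$ be a local endomorphism of $R$ with $c_\infty<\infty$. Then:
\begin{enumerate}
\item $c_\infty$ is a weak Perron number of degree at most $d$;
\item there is $\delta>0$ such that $\delta c_\infty^n\le c(\sigma^n)\le c_\infty^n$ for all $n\ge0$;
\item there is a semivaluation $v$ on $R$ with $v(\m)=1$ and $v(\sigma(a))=c_\infty\cdot v(a)$ for all $a\in R$.
\end{enumerate}
\end{thm}
\begin{proof}
The upper bound in (2) holds because $c_\infty=\sup_n c(\sigma^n)^{1/n}$.

\medskip\noindent
\textbf{Case I. $R$ contains a field.}

The endomorphism $\sigma$ extends to the completion of $R$, with the same numbers $c(\sigma^n)$. A semivaluation as in (3) on the completion restricts to one on $R$. So by Cohen's structure theorem we may assume that $R=k[[x]]$.

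By Lemma \ref{limit}, the $\rho_N$ are at most $c_\infty$ and tend to $c_\infty$. By Theorem \ref{integral} and Remark \ref{northcott}, they lie in a finite set. Hence there is $N_0$ with
$$\rho_{N_0}=c_\infty.$$
This proves (1), and Lemma \ref{limit} gives (2) with $\delta=1/N_0$.

By \eqref{almost}, the sequence $c_\infty^{-n}\,v_{N_0}\sigma^n$ is non-decreasing. Its values on $\m$ satisfy
$$c_\infty^{-n}(v_{N_0}\sigma^n)(\m)\le N_0\,c_\infty^{-n}c(\sigma^n)\le N_0.$$
So its limit $v$ is proper, and $v\sigma=c_\infty v$. Rescaling $v$ gives (3).

\medskip\noindent
\textbf{Case II. $R$ contains no field.}

Then $\m$ contains a prime number $p$ that is non-zero in $R$. Since $\sigma(p)=p$, we have $c(\sigma^n)\le\ord(p)$ for all $n$. So $c_\infty=1$, and $c(\sigma^n)=1$ for all $n$. This gives (1) and (2). The sequence $\ord\circ\,\sigma^n$ is non-decreasing, and its limit satisfies (3).
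\end{proof}

\begin{rmk}\label{finite}
The hypothesis $c_\infty<\infty$ holds in the usual situations. If $\m^r\subseteq\sigma(\m)R$, then $\m^{r^n}\subseteq\sigma^n(\m)R$, so $c_\infty\le r$.

Next let $\sigma$ be a $k$-algebra endomorphism of $k[[x]]$, where $k$ has characteristic zero, and suppose that its Jacobian determinant $\Delta$ is non-zero. By the chain rule, $\Delta\cdot\sigma(\partial_iP)$ lies in the ideal generated by the partial derivatives of $\sigma(P)$. Hence
$$\ord\sigma(P)\le1+\ord\Delta+\ord\sigma(\partial_iP)\qquad\mbox{for all }i.$$
Induction on $\ord P$ gives $\ord\sigma(P)\le(1+\ord\Delta)\ord P$, and so $c_\infty\le1+\ord\Delta$.
\end{rmk}

\begin{cor}
Let $f:(\C^d,0)\to(\C^d,0)$ be a dominant holomorphic germ. Then $c_\infty$ is an algebraic integer of degree at most $d$, and there is $\delta>0$ such that $\delta c_\infty^n\le c(f^n)\le c_\infty^n$ for all $n$.
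\end{cor}

Combining Theorem \ref{main} with Example \ref{monomial} and Remark \ref{northcott}, we also obtain:

\begin{cor}
The finite asymptotic attraction rates of local endomorphisms of regular local rings are exactly the weak Perron numbers. In a given dimension, only finitely many of them lie below a given bound.
\end{cor}

\bigskip
\section{Finite Determinacy}
The equality $\rho_{N_0}=c_\infty$ concerns generic perturbations. We finish by showing that all perturbations of high order preserve the rate, even when they vary from one iteration to the next.

Let $R=k[[x]]$, with $k$ any field. We say that two local $k$-algebra endomorphisms $\sigma,\sigma'$ of $R$ \textit{agree to order $N$} if $h_i:=\sigma'(x_i)-\sigma(x_i)$ lies in $\m^N$ for all $i$. Then $\sigma'(P)=\sum_I\sigma(P_{(I)})h^I$ by Taylor's formula. Hence, for all $P\in R$ and all proper $u$,
\begin{equation}\label{taylor}
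\sigma'(P)-\sigma(P)\in\m^N\qquad\mbox{and}\qquad u\sigma'\ge\Phi_Nu,
\end{equation}
where $\Phi_N$ is the operator attached to $\sigma$.

\begin{thm}\label{jet}
Let $\sigma$ be a local $k$-algebra endomorphism of $k[[x]]$ with $\rho:=c_\infty(\sigma)<\infty$. There are $N\geq1$ and $\delta>0$ such that, for all $n$ and all $\sigma_1,\ldots,\sigma_n$ that agree with $\sigma$ to order $N$,
$$\delta\rho^n\le c(\sigma_1\cdots\sigma_n)\le\rho^n.$$
In particular, $c_\infty(\sigma')=c_\infty(\sigma)$ whenever $\sigma'$ agrees with $\sigma$ to order $N$.
\end{thm}
\begin{proof}
Take $N_0$ with $\rho_{N_0}=\rho$. If $\sigma'$ agrees with $\sigma$ to order $N\ge N_0$, then $v_{N_0}\sigma'\ge\rho v_{N_0}$ by \eqref{taylor}. Since $\ord\le v_{N_0}\le N_0\ord$, the lower bound holds with $\delta=1/N_0$.

For the upper bound, let $w_0$ be the positive multiple of $v_{N_0}$ for which the eigenvaluation $v:=\lim_j\rho^{-j}w_0\sigma^j$ from the proof of Theorem \ref{main} has $v(\m)=1$. Choose a $v$-basis $z$ with $v(z_1)=1$. Since $v\sigma=\rho v$, the tuple $\sigma(z)$ is $v$-generic. Apply Lemma \ref{stable} with $y=\sigma(z)$ to get pairs $(G_i,\gamma_i)$. Fix $j$ so large that $\rho^{-j}w_0(\sigma^jG_i)>\gamma_i$ for all $i$.

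For $N\ge N_0$ put $w:=\rho^{-j}\Phi_N^jw_0$. We have $\Phi_Nw_0\ge\Phi_{N_0}w_0=\rho w_0$. Monotonicity and \eqref{bounds} now give
$$\Phi_Nw\ge\rho w,\qquad w_0\le w\le v,\qquad w\ge\rho^{-j}\min\{w_0\sigma^j,\,Nw_0(\m)\}.$$
So we can fix $N$ so large that $w(G_i)>\gamma_i$ for all $i$ and $Nw_0(\m)>\rho\max_iv(z_i)$. Let $\U$ be the set of semivaluations $u\ge w$ that agree with $v$ on $k[z]$. It contains $v$.

Let $u\in\U$, and let $\sigma'$ agree with $\sigma$ to order $N$. By \eqref{taylor},
$$u\sigma'\ge\Phi_Nu\ge\Phi_Nw\ge\rho w.$$
By Lemma \ref{stable}, $u(\sigma(z_i))=\rho v(z_i)$ and $\sigma(z)$ is $u$-generic. Moreover,
$$u(\sigma'(z_i)-\sigma(z_i))\ge Nu(\m)\ge Nw_0(\m)>\rho v(z_i),$$
so $\sigma'(z_i)$ and $\sigma(z_i)$ have the same $u$-initial form. Hence $u\sigma'=\rho v$ on $k[z]$. We have shown that $\rho^{-1}u\sigma'\in\U$.

By induction, $\rho^{-n}v\sigma_1\cdots\sigma_n\in\U$. Since $\ord\le v$, evaluating at $z_1$ gives
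$$c(\sigma_1\cdots\sigma_n)\le v(\sigma_1\cdots\sigma_n(z_1))=\rho^n,$$
as required.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AX} M. Abboud and J. Xie, \textit{Dynamical degrees of twisted rational maps}, preprint, arXiv:2608.09275.

\bibitem{X} \textit{Attraction rates of local endomorphisms of two-dimensional regular local rings}, preprint, arXiv:2612.16557.

\bibitem{BDJ} J. Bell, J. Diller and M. Jonsson, \textit{A transcendental dynamical degree}, Acta Math. \textbf{225} (2020), 193--225.

\bibitem{B} V. Berkovich, \textit{Spectral theory and analytic geometry over non-Archimedean fields}, Math. Surveys Monogr. 33, Amer. Math. Soc., 1990.

\bibitem{BS} J. Blanc and I. van Santen, \textit{Dynamical degrees of affine-triangular automorphisms of affine spaces}, Ergodic Theory Dynam. Systems \textbf{42} (2022), 3551--3592.

\bibitem{DF} N.-B. Dang and C. Favre, \textit{Spectral interpretations of dynamical degrees and applications}, Ann. of Math. \textbf{194} (2021), 299--359.

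\bibitem{D} R. Datta, \textit{Uniform approximation of Abhyankar valuation ideals in function fields of prime characteristic}, Trans. Amer. Math. Soc. \textbf{373} (2020), 319--341.

\bibitem{DEL} J.-P. Demailly, L. Ein and R. Lazarsfeld, \textit{A subadditivity property of multiplier ideals}, Michigan Math. J. \textbf{48} (2000), 137--156.

\bibitem{ELS} L. Ein, R. Lazarsfeld and K. E. Smith, \textit{Uniform approximation of Abhyankar valuation ideals in smooth function fields}, Amer. J. Math. \textbf{125} (2003), 409--440.

\bibitem{FJ} C. Favre and M. Jonsson, \textit{Eigenvaluations}, Ann. Sci. \'Ecole Norm. Sup. \textbf{40} (2007), 309--349.

\bibitem{GR1} W. Gignac and M. Ruggiero, \textit{Growth of attraction rates for iterates of a superattracting germ in dimension two}, Indiana Univ. Math. J. \textbf{63} (2014), 1195--1234.

\bibitem{GR2} W. Gignac and M. Ruggiero, \textit{Local dynamics of non-invertible maps near normal surface singularities}, Mem. Amer. Math. Soc. \textbf{272} (2021).

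\bibitem{HP} B. Hasselblatt and J. Propp, \textit{Degree-growth of monomial maps}, Ergodic Theory Dynam. Systems \textbf{27} (2007), 1375--1397.

\bibitem{J} M. Jonsson, \textit{Dynamics on Berkovich spaces in low dimensions}, in: Berkovich spaces and applications, Lecture Notes in Math. 2119, Springer, 2015, 205--366.

\bibitem{La} R. Lazarsfeld, \textit{Positivity in algebraic geometry II}, Springer, 2004.

\bibitem{Li} D. Lind, \textit{The entropies of topological Markov shifts and a related class of algebraic integers}, Ergodic Theory Dynam. Systems \textbf{4} (1984), 283--300.

\bibitem{LM} Y. Luo and S. Meng, \textit{Log Calabi--Yau structure for endomorphisms on $\mathbf{P}^n$}, preprint, arXiv:2608.02114.

\bibitem{P} K. Pal, \textit{Multiplicative valued difference fields}, J. Symbolic Logic \textbf{77} (2012), 545--579.

\bibitem{St} The Stacks Project Authors, \textit{The Stacks Project}, \url{https://stacks.math.columbia.edu}.

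\bibitem{Y} S. Yoshikawa, \textit{Construction of log Calabi--Yau boundaries from int-amplified endomorphisms}, preprint, arXiv:2610.09437.

\end{thebibliography}

\end{document}
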